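\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sbb}{\mathbb S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sC}{\mathsf C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bl}{\mathbf l}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\pd}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Fluctuations and strong convergence of the\\ Yang--Mills measure on the sphere}
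\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the $U(N)$ Yang--Mills measure on a sphere of area $T$, normalized traces of holonomies are known to converge in probability to the master field. We sharpen this for all loops of finite length and for every $T$, including the critical value $\pi^2$. The error is of order $1/N$ in every $L^p$. After rescaling it converges to a Gaussian field, plus, when $T>\pi^2$, an independent discrete Gaussian term carried by the degree of the bundle. Operator norms of polynomials in the holonomies converge too. The proofs rest on an exact formula at finite $N$, which expresses Wilson loop expectations through a Gaussian connection in a random constant background. It also gives the master field of any loop as an absolutely convergent series.
\end{abstract}

\tableofcontents

\section{Introduction}
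The Yang--Mills measure attaches a random holonomy $H_\gamma$ in a compact group to each path $\gamma$ of finite length on a surface \cite{L10}. Singer \cite{Si} raised the mathematical problem of describing it for the group $U(N)$ when $N$ is large. On the plane, much is known. Normalized traces converge to a deterministic function of loops, the master field, by Anshelevich \& Sengupta \cite{AS} and L\'evy \cite{L17}. Their fluctuations are Gaussian, by Dahlqvist \cite{D16}. Collins, Dahlqvist \& Kemp \cite{CDK} proved convergence of operator norms for independent unitary Brownian motions, from which the planar field is built.

This independence is lost on a closed surface. Dahlqvist \& Norris \cite{DN} proved convergence in probability on the sphere, for all loops of finite length; the step from simple loops to loops with crossings was found also by Hall \cite{Ha}. Convergence in probability has since been established on the torus by Dahlqvist \& Lemoine \cite{DL} and in higher genus by Dahlqvist \cite{D26}. On the sphere, where there is a phase transition at area $T=\pi^2$ \cite{DK}, the law of large numbers of \cite{DN} has, to our knowledge, remained the best result for general loops.

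We improve it in three ways, each valid for all $T>0$ and all loops of finite length. Theorem \ref{RATE} gives the optimal rate of convergence. Theorem \ref{CLT} identifies the fluctuations, and shows that they cease to be Gaussian beyond the transition. Theorem \ref{STRONG} gives strong convergence: polynomials in the holonomies have no outlying eigenvalues. We treat only the sphere and the group $U(N)$.

The argument of \cite{DN} is an induction on the number of crossings, whose constants grow with that number. We replace it by an exact formula, Theorem \ref{GF}, in which a loop enters only through iterated integrals of a bounded kernel. This kernel is the propagator of the holomorphic gauge. Bassetto \& Griguolo \cite{BG} found that it gives the zero-instanton part of a simple Wilson loop; see also Giombi \& Pestun \cite{GP}. Nguyen \cite{Ng} proved that it gives the small-coupling expansion for simple loops on the sphere, and that it does not reproduce the planar measure. The new point is that adding a constant background field, distributed as the discrete $\beta$-ensemble of \cite{DK,DN}, makes the expansion exact for all loops. A closed formula for the master field was proposed by Rusakov \cite{Ru}, and one was proved in \cite{DN} for splittable loops. L\'evy \cite{L26} has a different exact formula at finite $N$, a sum over highest weights attached to faces.

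We analyse the ensemble by Nekrasov's equations, following Borodin, Gorin \& Guionnet \cite{BGG1}. Away from criticality, fluctuations of the form `Gaussian plus discrete Gaussian' are established for a wide class of discrete ensembles by Borot, Gorin \& Guionnet \cite{BGG2}. We need the critical case and expansions to all orders, so we argue directly, using theorems of Liechty \& Wang \cite{LW} and Baik \& Liu \cite{BL}. The passage to operator norms is a variant of the polynomial method of Chen, Garza-Vargas, Tropp \& van Handel \cite{CGTV}.

Section \ref{SET} states the results. Section \ref{MM} proves the exact formula and Section \ref{ENS} treats the ensemble. Section \ref{FL} deduces the rate and the fluctuations, and Section \ref{SC} proves strong convergence.

\section{Setting and statement of the main results}\label{SET}
\subsection{Yang--Mills measure and the degree}
Give $\mathfrak u(N)$ the inner product $N\Tr(XY^*)$, and write $\tr=N^{-1}\Tr$. For an orthonormal basis $(X_a)$,
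\begin{equation}\label{CAS}
\sum_a\Tr(X_aAX_aB)=-\frac1N\Tr A\Tr B,\qquad \sum_a\Tr(X_aA)\Tr(X_aB)=-\frac1N\Tr(AB).
\end{equation}
The irreducible characters $\chi_\la$, of dimension $d_\la$, are indexed by integers $\la_1\ge\dots\ge\la_N$. Put $\varrho_j=(N+1)/2-j$ and $c_\la=(|\la+\varrho|^2-|\varrho|^2)/N$. Adding $\tau\in\R$ to a vector means adding it to each entry. Set
$$
p^\tau_t=\sum_\la d_\la e^{-tc_{\la+\tau}/2}\chi_\la .
$$
Then $p=p^0$ is the heat kernel. If $B$ is Brownian motion in $U(N)$, the continuous argument $\vartheta_t$ of $\det B_t$ is a standard Brownian motion, and $p_t^\tau$ is the density of $\E(e^{-i\tau\vartheta_t};B_t\in\cdot\,)$.

Let $\Sbb_T$ be the oriented round sphere of area $T$. The Yang--Mills holonomy field \cite{L10} is a multiplicative random map $H$ from paths of finite length to $U(N)$, characterized by two properties. It is continuous in probability when paths with fixed endpoints converge uniformly and their lengths converge. On a discretization, that is, a graph whose faces are discs, the edge holonomies have density $p_T(1)^{-1}\prod_fp_{|f|}(h_{\pd f})$, where $|f|$ is the area and $\pd f$ the positive boundary of the face $f$. The planar field is defined likewise, by a product over bounded faces with no normalization.

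The measure is a mixture over the topological types of bundle \cite{L06}. We define the \emph{degree} $\kappa_N$ as follows. Given the holonomies on a discretization, choose independent $x_f$ with the law of $\vartheta_{|f|}$ given $B_{|f|}=H_{\pd f}$, and put $\kappa_N=\sum_fx_f/2\pi\in\Z$. Then
\begin{equation}\label{TW}
\E(e^{-2\pi i\tau\kappa_N};H_e\in dh_e\text{ for all }e)=p_T(1)^{-1}\prod_fp^\tau_{|f|}(h_{\pd f})\prod_edh_e .
\end{equation}
This is consistent under subdivision, since $p^\tau$ is a convolution semigroup. For fixed $N$ we have $\PP(|x_f|\ge\pi)=O(|f|^2)$, so on a fine graph all the $x_f$ are principal arguments with high probability. Thus $\kappa_N$ is a function of $H$: it is the limit in probability of $\sum_f\operatorname{Arg}\det H_{\pd f}/2\pi$ along piecewise analytic discretizations of vanishing mesh. Note that $\kappa_N$ has a symmetric law.

\subsection{The discrete $\beta$-ensemble}
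Let $\Delta(\La)=\prod_{j<k}(\La_j-\La_k)$. For $\tau\in\R$ define a positive measure by
$$
\sE^\tau(F)=Z_N^{-1}\sum_{\La=(\la+\varrho+\tau)/N}\Delta(\La)^2e^{-NT|\La|^2/2}F(\La),
$$
where $Z_N$ is chosen so that $\sE^0(1)=1$. We regard $\La$ also as a diagonal matrix and put $m_j=\tr\La^j$.

We recall some facts from \cite{GM,LM}, which are collected in \cite{DN}. Under $\sE^0$ the empirical measure of $\La$ obeys a large deviation principle at speed $N^2$, with a unique minimizer $\rho_T(x)dx$. The density is even, H\"older continuous and supported on $[-\beta,\beta]$. For $T\le\pi^2$ it is the semicircle density with $\beta=2/\sqrt T$, and we set $\alpha=0$. For $T>\pi^2$, define a modulus $\mathrm k\in(0,1)$ by $T=8\mathrm E\mathrm K-4(1-\mathrm k^2)\mathrm K^2$, where $\mathrm K,\mathrm E$ are the complete elliptic integrals. Then $\beta=4\mathrm K/T$, and $\rho_T=1$ on $[-\alpha,\alpha]$ with $\alpha=\mathrm k\beta$. In all cases the Stieltjes transform $G$ of $\rho_T$ has boundary values $Tx/2\mp i\pi\rho_T(x)$ for $\alpha\le|x|\le\beta$. Put $\mu_j=\int x^j\rho_T(x)dx$.

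By \eqref{TW}, $\kappa_N$ has the law of the winding number of the determinant of the Brownian loop in $U(N)$, which is the total winding number of its eigenvalues. By \cite[Theorem 1.2]{LW}, it converges in law to a variable $\kappa$, where $\kappa=0$ for $T\le\pi^2$ and
\begin{equation}\label{KAP}
\PP(\kappa=k)\propto\exp\Big\{-\frac{\pi k^2\,\mathrm K(\sqrt{1-\mathrm k^2})}{2\mathrm K(\mathrm k)}\Big\},\quad k\in\Z,\qquad\text{for }T>\pi^2 .
\end{equation}

\subsection{A Gaussian formula for Wilson loops}
Finitely many loops of finite length always miss some point $o\in\Sbb_T$. Lambert's equal-area projection identifies $\Sbb_T\setminus\{o\}$ with the disc $\{|z|<\sqrt{T/\pi}\}$, so we may view the loops as planar. Let $\bl=(l_1,\dots,l_n)$ be a family of planar loops of finite length, and write $z_s$ for the point with parameter $s$.

A \emph{diagram} $D$ is a finite ordered list of marks on each loop, together with a set of $e(D)$ disjoint pairs of marks, called chords. The other $d(D)$ marks are \emph{legs}. Set
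$$
K(z)=\frac{\bar z}{4\pi z},\qquad
I_D(\bl)=\int\prod_{\text{chords }\{s,u\}}K(z_s-z_u)\prod_{\text{legs }s}\frac{\bar z_s}{2i}\prod_{\text{marks }s}dz_s ,
$$
where the marks on each loop range over its parameter interval in their given order. The \emph{faces} of $D$ are the cycles of the permutation which exchanges the ends of each chord and then moves to the cyclically next mark. A loop without marks counts as one face. Write $d(f)$ for the number of legs in the face $f$, and define
\begin{equation}\label{WDEF}
\cW_\La(\bl)=\sum_D(-1/N)^{e(D)}I_D(\bl)\prod_f\Tr\La^{d(f)} .
\end{equation}
By \eqref{CAS}, this is the Wick expansion of the product of the traces of holonomies for the complex connection $(\bar z\La/2i+\sum_aA_a(z)X_a)dz$, where the $A_a$ are independent centred Gaussian fields with $\E A_a(z)A_a(w)=K(z-w)$. If the loops have total length $L$ and lie in $\{|z|\le r\}$, then bounding the integrand and counting partial pairings gives
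\begin{equation}\label{ABS}
\sum_D|I_D(\bl)|\,y^{d(D)}\le\exp\{Lry/2+L^2/8\pi\},\qquad y\ge0 .
\end{equation}
So \eqref{WDEF} converges absolutely.

\begin{thm}\label{GF}
For all $N$, $T$, $\tau$ and all loops $l_1,\dots,l_n$ of finite length in $\Sbb_T\setminus\{o\}$,
$$
\E\Big(e^{-2\pi i\tau\kappa_N}\prod_{j=1}^n\Tr H_{l_j}\Big)=\sE^\tau(\cW_\La(\bl)).
$$
\end{thm}

A diagram is \emph{connected} if its chords connect all $n$ loops. Its genus $g\ge0$ is then given by $n-e(D)+\#\text{faces}=2-2g$. For a sequence $x=(x_j)_{j\ge0}$ with $x_0=1$, of at most exponential growth, set
$$
F_g(\bl;x)=\sum_{D\text{ connected, of genus }g}(-1)^{e(D)}I_D(\bl)\prod_fx_{d(f)} .
$$

\subsection{Rate of convergence and fluctuations}
Write $\Phi_T(l)=\lim_N\E(\tr H_l)$ for the master field of \cite{DN}.

\begin{thm}\label{RATE}
For all $T>0$ and all loops $l$ of finite length, $\Phi_T(l)=F_0(l;\mu)$. Given $L,p<\infty$, there is a constant $C=C(T,L,p)$ such that, for all $N$ and all loops $l$ in $\Sbb_T$ of length at most $L$,
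$$
\|\tr H_l-\Phi_T(l)\|_{L^p}\le C/N .
$$
If $T\ne\pi^2$, then also $|\E(\tr H_l)-\Phi_T(l)|\le C/N^2$.
\end{thm}

By Borel--Cantelli, the convergence is almost sure under any coupling of the fields for different $N$. To describe the fluctuations, put
$$
\mathsf s(z)=\sqrt{(z^2-\alpha^2)(z^2-\beta^2)}\sim z^2,\qquad h_T=\tfrac12(\alpha^2+\beta^2)-2/T,
$$
and define $\psi_j$ and $B_{jk}$ by the expansions at infinity $1/\mathsf s(z)=\sum_{j\ge1}\psi_jz^{-j-1}$ and
\begin{equation}\label{BDEF}
B(\zeta,\omega)=\frac1{2(\zeta-\omega)^2}\Big(\frac{(\zeta\omega-\alpha^2)(\zeta\omega-\beta^2)-h_T(\zeta-\omega)^2}{\mathsf s(\zeta)\mathsf s(\omega)}-1\Big)=\sum_{j,k\ge1}\frac{B_{jk}}{\zeta^{j+1}\omega^{k+1}} .
\end{equation}
Writing $\pd_jF(l)$ for the derivative of $F_0(l;x)$ in $x_j$ at $x=\mu$, set
$$
\Psi(l)=\frac{2\pi}T\sum_j\psi_j\,\pd_jF(l),\qquad
\Gamma(l,l')=F_0(l,l';\mu)+\sum_{j,k}B_{jk}\,\pd_jF(l)\,\pd_kF(l').
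$$

\begin{thm}\label{CLT}
For all $T>0$, in finite-dimensional distributions indexed by loops of finite length,
$$
\big(\kappa_N,\ (\Tr H_l-N\Phi_T(l))_l\big)\to\big(\kappa,\ (\xi(l)+i\kappa\Psi(l))_l\big).
$$
Here $\xi$ is a centred complex Gaussian field, independent of $\kappa$, with $\xi(l^{-1})=\overline{\xi(l)}$ and $\E\,\xi(l)\xi(l')=\Gamma(l,l')$. All joint moments of the variables $\Tr H_l-N\Phi_T(l)$ converge.
\end{thm}

For a small positive circle $l$ of area $a$ centred at $0$, we have $I_D=O(a^{e(D)+d(D)})$. Hence $\Gamma(l,l^{-1})=a+O(a^2)$ and $\Psi(l)=2\pi a/T+O(a^2)$. So the rate $1/N$ is optimal for every $T$, and the limit field is Gaussian if and only if $T\le\pi^2$.

\subsection{Strong convergence}
Let $P=\sum_ja_jl_j$ be a finite complex linear combination of loops of finite length with a common base point. Such combinations are multiplied by concatenation, and $P^*=\sum_j\bar a_jl_j^{-1}$. Extend $H$ and $\Phi_T$ linearly. The norm of $P$ in the operator representation of the master field constructed in \cite{DN} is
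$$
\|P\|_T=\lim_{n\to\infty}\Phi_T((P^*P)^n)^{1/2n}.
$$
If $P=P^*$, let $\nu_P$ be the probability measure on $\R$ with moments $\Phi_T(P^n)$.

\begin{thm}\label{STRONG}
For all $T>0$ and all $P$, the operator norm $\|H_P\|$ converges in probability to $\|P\|_T$. If $P=P^*$, the spectrum of $H_P$ converges in probability to the support of $\nu_P$ in the Hausdorff metric.
\end{thm}

\subsection{Outline of the main argument}
We fix the highest weight $\la$ of the face containing $o$, and compare the resulting Wilson loop functional with $\cW_\La$ for $\La=(\la+\varrho)/N$. Both satisfy the Makeenko--Migdal equations, and they agree on concentric circles. An induction on the order in the area, in place of the number of crossings, shows that they are equal. This gives Theorem \ref{GF}.

All asymptotics then reduce to those of the moments $m_j$. Once the degree is fixed, loop equations determine these to all orders, except that at $T=\pi^2$ they leave the law of $m_2$ free. That law is governed by the Tracy--Widom distribution function. Theorems \ref{RATE} and \ref{CLT} follow from the first terms of the expansion.

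For Theorem \ref{STRONG}, we use unitarity to show that every coefficient in the expansion, evaluated on a Chebyshev polynomial of $P$, grows subexponentially in the degree of that polynomial. At $T=\pi^2$ this requires the fact that the Tracy--Widom distribution function solves no linear differential equation with polynomial coefficients.

\section{Makeenko--Migdal equations and the Gaussian formula}\label{MM}
Throughout this section $N$ and $\la$ are fixed, and $\La=(\la+\varrho)/N$. We write $z\wedge w=\im(\bar zw)$, and $a(l)=\oint_l\bar z\,dz/2i$ for the signed area of $l$.

\subsection{Reduction to the plane}
Let $\bl$ be a family of closed polygons, and let $l_0$ be a positively oriented convex polygon around them. Under the \emph{planar} Yang--Mills measure, set
$$
\cY_\la(\bl)=\E\Big(\overline{\chi_\la(H_{l_0})}\prod_j\Tr H_{l_j}\Big)\Big/\E\big(\overline{\chi_\la(H_{l_0})}\big).
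$$
Take a discretization containing all these loops and expand each heat kernel in characters, so that each face $f$ receives a weight $\la_f$. Consider the integral over the holonomy of one edge. It vanishes unless the weights on the two sides differ, in $\ell^1$-norm, by at most the number of passages of $\bl$ along the edge. It also vanishes unless the sum of the entries on the right, minus that on the left, is the net number of passages. Hence $\cY_\la(\bl)$ is a finite linear combination of the exponentials
\begin{equation}\label{EXP}
\exp\Big\{-\frac12\sum_f|f|(c_{\la_f}-c_\la)\Big\},
\end{equation}
where $f$ now runs over the bounded components of the complement of $\bl$. The coefficients depend only on the combinatorial type of $\bl$. In particular $l_0$ plays no role. Moreover, in each term, $\sum_j(\la_f)_j=\sum_j\la_j-n(f)$, where $n(f)$ is the total winding number of $\bl$ around $f$.

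Now expand \eqref{TW} in the same way. Since $c_{\la+\tau}=c_\la+2\tau\sum_j\la_j/N+\tau^2$, we get, for polygons in the chart of $\Sbb_T$,
\begin{equation}\label{MIX}
\E\Big(e^{-2\pi i\tau\kappa_N}\prod_j\Tr H_{l_j}\Big)=p_T(1)^{-1}\sum_\la d_\la^2e^{-Tc_{\la+\tau}/2}\,e^{\tau\sum_ja(l_j)/N}\,\cY_\la(\bl).
\end{equation}
The main step is the following identity. Its case $\la=0$ is a Gaussian formula for the planar Yang--Mills measure.

\begin{prop}\label{PLANE}
For all families of closed polygons, $\cY_\la(\bl)=\cW_\La(\bl)$.
\end{prop}

Both sides are continuous in the vertices. For $\cY_\la$ this follows from the continuity of $H$, after joining the moving base points to fixed ones. For $\cW_\La$ we have more: it is continuous whenever the parametrizations converge uniformly and their derivatives converge in $L^1$. This follows by dominated convergence, because $K$ is bounded and $\{z_s=z_u\}$ is null for $|dz_s||dz_u|$.

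\subsection{Makeenko--Migdal equations for moving polygons}
Call a family \emph{generic} if no three vertices are collinear and no three of the lines carrying its sides are concurrent or all parallel. This is the non-vanishing of a non-zero real polynomial in the vertices. At a crossing $x$ of a generic family, label the two parameters $s_x,u_x$ so that $z'_{s_x}\wedge z'_{u_x}>0$. Let $\bl^x$ be the family obtained by exchanging the outgoing strands at $x$, which either splits one loop or merges two.

Let $\bl(t)$ be a smooth path of generic families, parametrized affinely on each side, such that every $a(l_j(t))$ is constant. Write $\dot z=\pd z/\pd t$. As $\oint_{l_j}\dot z\wedge dz=\frac d{dt}a(l_j)=0$, there is a continuous function $\varphi$ on the parameter circles with $d\varphi=\dot z\wedge dz$.

\begin{lem}\label{MML}
Both $U=\cY_\la$ and $U=\cW_\La$ satisfy
\begin{equation}\label{MME}
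\frac d{dt}U(\bl)=\frac1N\sum_x\big(\varphi(u_x)-\varphi(s_x)\big)U(\bl^x).
\end{equation}
\end{lem}

\begin{proof}[Proof for $\cY_\la$]
List the faces at $x$ cyclically, starting between the outgoing strands, and let $D_x=\pd_1-\pd_2+\pd_3-\pd_4$ be the alternating sum of derivatives in their areas. We use the planar Makeenko--Migdal equation of L\'evy \cite{L17}; see also \cite{DHK}. It states that $D_x\E(f)=-\E(\sum_a\nabla^1_{X_a}\nabla^2_{X_a}f)$ for any smooth function $f$ of the holonomies of paths which pass straight through $x$, where $\nabla^1_X,\nabla^2_X$ insert $X$ at the start of the two outgoing edges. By \eqref{CAS}, this gives $D_x\cY_\la(\bl)=\cY_\la(\bl^x)/N$.

Across an arc between successive crossings, area passes from the face on the right to the face on the left at a rate equal to the increment of $\varphi$ along the arc. Collecting the four endpoint terms at each crossing shows that the vector of areas has velocity $\sum_x(\varphi(u_x)-\varphi(s_x))D_x$.
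\end{proof}

\begin{proof}[Proof for $\cW_\La$]
Let $K_\ve(z)=K(z)\chi(|z|/\ve)$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. Put $g=2i\bar\pd K_\ve$ and $\omega_\ve=-2i\bar\pd g$. Then
$$
g(z)=\frac i{2\pi z}\quad(|z|\ge\ve),\qquad |g(z)|+|\nabla K_\ve(z)|\le\frac C{|z|+\ve}.
$$
Also $\omega_\ve=\ve^{-2}\omega_1(\cdot/\ve)$ is even, is supported in $\{|z|\le\ve\}$ and has integral $1$.

On a bounded region we can write $K_\ve(z)=\sum_k\hat K_k\cos(k\cdot z)$ with rapidly decreasing complex coefficients. With independent standard real Gaussians $\gamma_k,\gamma'_k$, the field $\sum_k\hat K_k^{1/2}(\gamma_k\cos(k\cdot z)+\gamma_k'\sin(k\cdot z))$ is smooth and has covariance $K_\ve(z-w)$. Take independent copies $A_a$ and set
$$
A^\circ=\sum_aA_aX_a,\qquad A=\bar z\La/2i+A^\circ,\qquad M=2i\bar\pd A=\La+M^\circ .
$$
Let $J$ be the product over the loops of the traces of the solutions of $dh=hA\,dz$, $h_0=1$. By Wick's theorem, $\E J$ is the series \eqref{WDEF} with $K_\ve$ in place of $K$, and it tends to $\cW_\La$ as $\ve\to0$.

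Write $J(Y_s,Y'_u,\dots)$ for $J$ with matrices $Y,Y',\dots$ inserted at the parameters $s,u,\dots$. Expectations of $J$ with constant matrices inserted are given by similar series. They are bounded and piecewise Lipschitz in the positions of the insertions, uniformly in $\ve$. For constant $Y$ we have $d_sJ(Y_s)=J([A(z_s),Y]_s)dz_s$. The variation of a holonomy is the integral of the curvature, so $\pd_tJ=\oint J(M(z_s)_s)d\varphi(s)$. Integrating by parts,
\begin{equation}\label{VAR}
\pd_tJ=-\oint\varphi(s)\Big\{J\big((\bar\pd M)_s\big)d\bar z_s+J\big((\pd M+[A,M])_s\big)dz_s\Big\},
\end{equation}
with the fields evaluated at $z_s$.

We take expectations using Gaussian integration by parts. The components of $M^\circ(z)$ and $A^\circ(w)$ have covariance $g(z-w)$, and a variation $Y$ of $A$ changes $J$ by $\oint J(Y(z_u)_u)dz_u$. Put $J_2(s,u)=\sum_a\E J((X_a)_s,(X_a)_u)$, which is symmetric and continuous, even at $u=s$. Write $p=z_s-z_u$. Then
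\begin{align*}
\E J((\bar\pd M)_s)&=\oint\bar\pd g(p)J_2(s,u)\,dz_u,\\
\E J((\pd M)_s)&=\oint\pd g(p)J_2(s,u)\,dz_u=\oint g(p)\,d_uJ_2(s,u)-\oint\bar\pd g(p)J_2(s,u)\,d\bar z_u .
\end{align*}
By the invariance of $\sum_aX_a\otimes X_a$,
$$
d_uJ_2(s,u)=-\sum_a\E J([A(z_u),X_a]_s,(X_a)_u)\,dz_u .
$$
Next, $[A,M]=[A,M^\circ]+[A^\circ,\La]$, and a contraction within the first bracket gives $\sum_a[X_a,X_a]=0$. So
$$
\E J([A,M]_s)=\sum_a\oint\Big\{g(p)\E J([A(z_s),X_a]_s,(X_a)_u)-K_\ve(p)\E J([\La,X_a]_s,(X_a)_u)\Big\}dz_u .
$$
Add these formulas, split $A(z_s)-A(z_u)=\bar p\La/2i+A^\circ(z_s)-A^\circ(z_u)$, and integrate by parts once more in $A^\circ$. We obtain
\begin{equation}\label{VAR2}
\pd_t\E J=\iint\varphi(s)\,\omega_\ve(z_s-z_u)J_2(s,u)\,(z_s'\wedge z_u')\,ds\,du-\oint\varphi(s)(R_1+R_2)\,dz_s ,
\end{equation}
where, with $q=z_s-z_v$,
\begin{align*}
R_1&=\oint\Big(\frac{\bar p\,g(p)}{2i}-K_\ve(p)\Big)\sum_a\E J([\La,X_a]_s,(X_a)_u)\,dz_u,\\
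R_2&=\oint\!\!\oint g(p)\big(K_\ve(q)-K_\ve(q-p)\big)\sum_{a,b}\E J([X_b,X_a]_s,(X_a)_u,(X_b)_v)\,dz_u\,dz_v .
\end{align*}

The first factor in $R_1$ is bounded and vanishes for $|p|\ge\ve$, so $R_1=O(\ve)$. The sum in $R_2$ is antisymmetric in $u,v$, so we may antisymmetrize the kernel in $p,q$. The result vanishes when $|p|,|q|,|p-q|\ge\ve$, by the following relative of Arnold's identity:
$$
\frac1p\Big(\frac{\bar q}q-\frac{\bar q-\bar p}{q-p}\Big)-\frac1q\Big(\frac{\bar p}p-\frac{\bar q-\bar p}{q-p}\Big)=0 .
$$
The kernel is also bounded by $C/(|p|+|q|)\le C|pq|^{-1/2}$: use the bound on $g$ if $|p|\ge|q|/2$, and that on $\nabla K_\ve$ otherwise. Hence $R_2\to0$ boundedly.

In the first term of \eqref{VAR2} we may replace $\varphi(s)$ by $(\varphi(s)-\varphi(u))/2$. Pairs $s,u$ on one side contribute nothing, and pairs near a corner contribute $O(\ve)$. A crossing contributes $(\varphi(s_x)-\varphi(u_x))J_2(s_x,u_x)+O(\ve)$, and $J_2(s_x,u_x)\to-\cW_\La(\bl^x)/N$ by \eqref{CAS}. All the bounds are locally uniform in $t$, so we can integrate in $t$ and let $\ve\to0$ to obtain \eqref{MME}.
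\end{proof}

\subsection{Concentric circles}
\begin{lem}\label{CIRC}
Let $l_j$ be the circle centred at $0$ enclosing area $t_j$, with orientation $\ve_j=\pm1$, where $t_1<\dots<t_n$. Then $\cY_\la(\bl)=\cW_\La(\bl)$.
\end{lem}
\begin{proof}
For $z=r_je^{i\theta}$ and $w=r_ke^{i\theta'}$ on circles $j\le k$,
$$
K(z-w)\,dz\,dw=\frac1{4\pi^2}\Big(t_j-(t_k-t_j)\sum_{m\ge1}(z/w)^m\Big)d\theta\,d\theta',\qquad \frac{\bar z\,dz}{2i}=\frac{t_j\,d\theta}{2\pi},
$$
where the sum is absent if $j=k$. In \eqref{WDEF}, the weight of a configuration of marks depends only on their cyclic orders, so it is unchanged when all marks on circles $1,\dots,j$ are rotated together. A term which uses some $m\ge1$ on a chord from circle $j$ to a larger circle is multiplied under this rotation by a non-trivial character, since all the exponents have the same sign. Such terms therefore integrate to zero. What remains is the Wick expansion of
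$$
\E\prod_j\Tr\exp\{\ve_j(t_j\La+b_{t_j})\},
$$
where $b$ is Brownian motion in $\mathfrak u(N)$.

Define functions $f_x$ on the group and on the Lie algebra, antisymmetric in $x$, by
$$
f_x=\Delta(\varrho)\overline{\chi_{x-\varrho}},\qquad f_x(Y)=\Delta(x)\int_{U(N)}\exp\{-\Tr(xkYk^{-1})\}\,dk .
$$
Put $\ell=N\La$. By the Cameron--Martin formula, continued analytically in $\La$, and by conjugation invariance,
$$
\cW_\La(\bl)=\frac{\E\big(f_\ell(b_{t_n})\prod_j\Tr e^{\ve_jb_{t_j}}\big)}{\E f_\ell(b_{t_n})},\qquad\text{while}\qquad
\cY_\la(\bl)=\frac{\E\big(f_\ell(B_{t_n})\prod_j\Tr B_{t_j}^{\ve_j}\big)}{\E f_\ell(B_{t_n})} .
$$
Let $e^{i\theta_k}$, respectively $i\theta_k$, be the eigenvalues of the argument of $f_x$. By the formulas of Weyl and Harish-Chandra, in both cases $f_x$ is $\det(e^{-ix_j\theta_k})$ divided by a function of $\theta$ alone. So multiplication by $\sum_ke^{\pm i\theta_k}$ sends $f_x$ to $\sum_jf_{x\mp e_j}$. In both cases $f_x$ equals $\Delta(x)$ at the starting point. It is also an eigenfunction of the Laplacian, with eigenvalue $-|x|^2/N$ up to an additive constant, and this constant cancels in the ratios. The Markov property, applied at $t_n,\dots,t_1$ in turn, now evaluates both ratios as the same finite sum.
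\end{proof}

\subsection{Proof of Proposition \ref{PLANE} and Theorem \ref{GF}}
Put $U=\cY_\la-\cW_\La$. By \eqref{EXP} and \eqref{ABS}, the function $y\mapsto U(\sqrt y\,\bl)$ extends from $y>0$ to an entire function $\sum_ky^kU_k(\bl)$. These functions form a normal family when the vertices are bounded in number and position, as there are then only finitely many combinatorial types. By Vitali's theorem, each $U_k$ is continuous in the vertices.

Set $U_{-1}=0$, and suppose that $U_{k-1}$ vanishes on all families. Dilation by $\sqrt y$ multiplies $\varphi$ by $y$. So Lemma \ref{MML} shows that $U_k$ is constant along smooth paths of generic families with constant signed areas.

Fix a generic family $\bl$ of $M$-gons, $M\ge3$, with non-zero signed areas $a_j$. Let $O$ be the open set of families of $M$-gons whose signed areas have the same signs as the $a_j$. The signed area is a Hermitian form on $\C^M$, and the set where a Hermitian form is positive is connected. Hence $O$ is connected. Let $\mathsf r:O\to O$ dilate the $j$th polygon so that its signed area becomes $a_j$. The polynomial defining genericity, composed with $\mathsf r$, is real analytic on $O$ and non-zero at $\bl$. So it is non-zero on a dense set, and it has finitely many zeros on any segment in $O$ issuing from that set. It follows that the continuous function $U_k\circ\mathsf r$ is constant on $O$.

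Thus $U_k(\bl)$ equals the value of $U_k$ on regular $M$-gons centred at $0$ with the same signed areas. By continuity this holds also when $\bl$ is not generic, so we may subdivide sides and let $M\to\infty$. If the $|a_j|$ are distinct, the regular polygons are eventually nested, and then $\cY_\la$ takes the same value on them as on the limiting circles, at every scale. The Taylor coefficients of $\cW_\La$ converge to those for the circles. So $U_k(\bl)=0$ by Lemma \ref{CIRC}, and by continuity $U_k$ vanishes on all families. This proves Proposition \ref{PLANE}.

Adding a scalar to $\La$ multiplies each holonomy by a scalar, so
$$
\cW_{\La+\tau/N}(\bl)=e^{\tau\sum_ja(l_j)/N}\cW_\La(\bl).
$$
Also $d_\la$ is proportional to $\Delta(\La)$. So \eqref{MIX} gives Theorem \ref{GF} for polygons. For loops of finite length, take Lipschitz parametrizations and their dyadic polygonal interpolations. These converge uniformly, and their derivatives converge in $L^1$. Both sides pass to the limit, by the continuity of $H$ and by \eqref{ABS}. \qed

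\section{Asymptotics of the discrete $\beta$-ensemble}\label{ENS}
Fix $T_0>0$. If $T_0\ne\pi^2$ we take $T=T_0$ and $\delta=0$. If $T_0=\pi^2$ we allow $T=T_0+\delta$ with $|\delta|\le10N^{-2/3}$. Put $\epsilon=N^{-1}+|\delta|$. The objects $\rho,G,\mu_j,\alpha,\beta,\mathsf s$ refer to $T_0$. We assume that $N$ is large. Constants do not depend on $N$, $\delta$ or $\tau\in[0,1]$.

\subsection{The equilibrium measure}
Set $S(z)=G(z)-T_0z/2$. Let $\sigma$ be $\mathsf s/z$, $z\mathsf s$ or $\mathsf s$, according as $T_0<\pi^2$, $T_0=\pi^2$ or $T_0>\pi^2$.

\begin{lem}\label{EQ}
The functions $\cosh S$ and $\Theta=\sinh S/\sigma$ are entire. If $T_0\le\pi^2$, then $\Theta$ has no real zero. If $T_0>\pi^2$, its only real zero is $0$, and moreover $S'=-T_0(z^2-h_{T_0})/2\mathsf s$ and $\re S<0$ on $(0,\alpha)$.
\end{lem}
\begin{proof}
For $T_0\le\pi^2$ we have $S=-\frac12T_0\sqrt{z^2-\beta^2}$. On the cut, $|S|\le\sqrt{T_0}$, and $|S|=\pi$ only when $T_0=\pi^2$ and $z=0$. There $\sinh S$ has a double zero. The claims follow.

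Let $T_0>\pi^2$. Across the bands $\alpha<|x|<\beta$, both $S$ and $\mathsf s$ change sign. Across $(-\alpha,\alpha)$, $S$ jumps by $2\pi i$ and $\mathsf s$ is holomorphic. Near $\pm\beta$ the function $S^2$ is holomorphic, and near $\pm\alpha$ so is $(S+i\pi\operatorname{sgn}\im z)^2$. Hence $\cosh S$, $\Theta$ and $\mathsf sS'$ are entire, and expansion at infinity gives the formula for $S'$.

Now $\re S$ vanishes at $-\alpha,0,\alpha$, so the two zeros of $S'$ lie in $(-\alpha,0)$ and $(0,\alpha)$, and $\re S$ has no other zero in $(-\alpha,\alpha)$. Its sign follows from $\mathsf s(0)<0$. As $S'$ has no further zeros, $0<\rho<1$ on the bands, $S\ne0$ for real $|x|>\beta$, and $\sinh S$ vanishes exactly like a square root at the four endpoints.
\end{proof}

\subsection{Concentration}
Let $\rho_\La$ be the indicator function of the union of the intervals of length $1/N$ centred at the $\La_j$. Let $\La^*=\max_j|\La_j|$. For constants $R$ and $\eta$ chosen below, put
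$$
I=[-R,R]\ \text{ if }T_0\le\pi^2,\qquad I=[-R,-\eta]\cup[\eta,R]\ \text{ if }T_0>\pi^2 .
$$
Let $\Omega$ be the event that $\rho_\La=\rho$ almost everywhere off $I$. On $\Omega$, the function
$$
V(z)=\int\frac{\rho_\La(x)-\rho(x)}{z-x}\,dx=\sum_{j\ge1}v_jz^{-j-1}
$$
is holomorphic off $I$, with a deterministic bound on each compact set. All estimates involving $V$ will be locally uniform off $I$. Put
$$
\bar V=\sE^0(V\mid\Omega),\qquad \|F\|_p=\sup_{\tau\in[0,1]}\sE^\tau(|F|^p;\Omega)^{1/p}.
$$

\begin{lem}\label{CONC}
There are $R>\beta$ and, if $T_0>\pi^2$, $\eta\in(0,\alpha)$ such that
\begin{enumerate}
\item[\rm(a)] $\sE^\tau(e^{t\La^*};\Omega^c)\le Ce^{C(t+t^2)-cN}$ for all $t\ge0$, with $c>0$;
\item[\rm(b)] $\|V(z)-\bar V(z)\|_p=O(1/N)$ for all $p<\infty$;
\item[\rm(c)] $\bar V(z)$ differs by $O(\delta)$ from its value at $T=T_0$.
\end{enumerate}
\end{lem}
\begin{proof}
We have
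\begin{equation}\label{SHIFT}
\sE^\tau(F)=\sE^0\big(e^{-T\tau\Tr\La-T\tau^2/2}F(\La+\tau/N)\big),\qquad \sE^\tau(1)=\E(e^{-2\pi i\tau\kappa_N})\le1
\end{equation}
for all real $\tau$. So the exponential factor is bounded in $L^2(\sE^0)$ for $\tau\in[0,1]$. By Cauchy--Schwarz it suffices to treat $\tau=0$, provided that in (a) we allow a margin for the shift.

The measure $\sE^0$ is an orthogonal polynomial ensemble with weight $w(x)=e^{-NTx^2/2}$. The probability that the site $x$ is occupied is therefore the maximum of $w(x)p(x)^2/\sum_yw(y)p(y)^2$ over polynomials $p$ of degree less than $N$. Lagrange interpolation at $N$ consecutive sites in $[-1,1]$ bounds this by
$$
(2e(1+|x|))^{2N}e^{NT(1-x^2)/2}.
$$
Hence, for large $R$, we have $\sE^0(\La^*>x)\le Ce^{-cNx^2}$ for all $x\ge R-1$.

Let $T_0>\pi^2$ and put $u(x)=T_0x^2/2-2\int\log|x-y|\rho(y)dy$, so that $u'=-2\re S$. Then $u$ is constant on $[\alpha,\beta]$. By Lemma \ref{EQ}, $u\le u(\alpha)-2c$ on $[-2\eta,2\eta]$ for small $\eta,c>0$. The particles are $1/N$-separated, so the logarithmic singularity is uniformly integrable. Thus, if $\La^*\le R$ and the empirical measure lies in a suitable weak neighbourhood of $\rho$, there is a particle in $[\alpha,\beta]$, and moving it to a vacant site in $[-2\eta,2\eta]$ multiplies the probability by at least $e^{cN}$. Each configuration arises from $O(N^2)$ such moves. With the large deviation principle, this shows that a vacancy in $[-2\eta,2\eta]$ is exponentially unlikely. Part (a) follows by H\"older's inequality.

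Given $\Omega$, the particles which $\Omega$ does not freeze form an orthogonal polynomial ensemble in $[-R,R]$. This remains true after tilting by any factor $\exp\sum_jf(\La_j)$. If $\Pi$ is the projection kernel of such an ensemble and $f$ is real and $1$-Lipschitz, then, as in \cite{PS},
$$
\operatorname{Var}\sum_jf(\La_j)=\frac12\sum_{x,y}(f(x)-f(y))^2\Pi(x,y)^2\le\|(1-\Pi)x\Pi\|_{\rm HS}^2\le R^2,
$$
because $(1-\Pi)x\Pi$ has rank at most one. This bounds the second derivative of the log-Laplace transform of $\sum_jf(\La_j)$, which is therefore uniformly sub-Gaussian about its mean. On $\Omega$, up to a constant, $NV(z)$ is such a sum for a complex Lipschitz function $f$. This gives (b). Finally, the $T$-derivative of the conditional mean of $\sum_jf(\La_j)$ is $-\frac N2\operatorname{Cov}(\sum_jf(\La_j),|\La|^2)=O(N)$, which gives (c).
\end{proof}

Call $k\in\Z$ \emph{admissible} if $k=0$ or $T_0>\pi^2$. Then $\PP(\kappa_N=k)$ is bounded away from $0$. This follows from \eqref{KAP} for $k\ne0$, while \eqref{SHIFT} and Jensen's inequality give $\PP(\kappa_N=0)=\int_0^1\sE^\tau(1)d\tau\ge e^{-T/2}$. For admissible $k$, set
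$$
\av F_k=\frac1{\PP(\kappa_N=k)}\int_0^1e^{2\pi ik\tau}\,\sE^\tau(F;\Omega)\,d\tau .
$$
Then $|\av F_k|\le C\|F\|_1$ and $\av1_k=1+O(e^{-cN})$.

\subsection{Loop equations}
Let $\gamma$ be a smooth positive contour, with one component around each component of $I$, so close to $I$ that $\Theta$ has no zero on or inside it. For $\zeta$ outside $\gamma$, put
$$
\sC[f](\zeta)=\frac1{2\pi i}\oint_\gamma\frac{f(z)\,dz}{\zeta-z}.
$$
Then $\sC[\sigma V]=\sigma V-\pi_V$, where the polynomial $\pi_V(\zeta)$ is $0$, $v_1\zeta+v_2$ or $v_1$, according as $T_0<\pi^2$, $T_0=\pi^2$ or $T_0>\pi^2$. Fix $\zeta_1,\dots,\zeta_j$ outside $\gamma$. Let $Q=\prod_rV(\zeta_r)$, and let $Q_r$ be this product without its $r$th factor. We assign \emph{degree} one to $1/N$, to $\delta$ and to each value of $V$.

\begin{lem}\label{LOOP}
Let $\av\cdot$ denote $\sE^\tau(\,\cdot\,;\Omega)$ or $\av\cdot_k$. Up to errors $O(e^{-cN})$,
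\begin{equation}\label{NEK}
\begin{split}
\sigma(\zeta)\av{V(\zeta)Q}={}&\av{\pi_V(\zeta)Q}+\frac\delta2\sC[z\sigma](\zeta)\av Q\\
&-\frac1{2N^2}\sum_r\sC\Big[\frac{\sigma}{(\zeta_r-z)^2}\Big](\zeta)\av{Q_r}+\av{\sC[\mathcal R](\zeta)} .
\end{split}
\end{equation}
Here $\mathcal R$ is a fixed holomorphic function of $z$, the $\zeta_r$, and the variables $V(z),V(\zeta_r),1/N,\delta$. Its Taylor series in the latter variables has only terms of degree at least $j+2$. Moreover, up to errors $O(e^{-cN})$,
\begin{equation}\label{TRA}
T\av{v_1Q}_k=\frac{2\pi ik}N\av Q_k-\frac1{N^2}\sum_r\av{(G'+V')(\zeta_r)Q_r}_k .
\end{equation}
\end{lem}
\begin{proof}
We use the residue cancellation of \cite{BGG1}. Set
$$
Y(z)=e^{G(z)+V(z)}=\prod_r\frac{z-\La_r+1/2N}{z-\La_r-1/2N},\qquad Q^\pm(z)=\prod_r\big(V(\zeta_r)\pm b(\zeta_r-z)\big),
$$
where $b(z)=-\frac12\log(1-N^{-2}z^{-2})$. Consider
$$
\Xi(z)=e^{-Tz/2}Y(z)Q^+(z)+e^{Tz/2}Y(z)^{-1}Q^-(z).
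$$
Let $\La'$ be obtained from $\La$ by moving a particle from $z_0-1/2N$ to the vacant site $z_0+1/2N$, and put $\theta=\Delta(\La')/\Delta(\La)$. At $z_0$, the function $Y_\La$ has residue $\theta/N$, and $Y_{\La'}^{-1}$ has residue $-1/(N\theta)$. The weight of $\La'$ is $\theta^2e^{-Tz_0}$ times that of $\La$. Also $Q^+_\La(z_0)=Q^-_{\La'}(z_0)$. So the two weighted residues of $\Xi$ cancel, and every pole inside $\gamma$ is paired in this way.

The residues of $Y^{\pm1}$ are at most $N^{-1}\prod_{r<N}(1+1/r)=1$ in modulus. If only one of $\La,\La'$ lies in $\Omega$, the uncancelled term is therefore bounded by a constant times the weight of the other. By Lemma \ref{CONC}(a), it follows that $\av{\sC[\Xi/\Theta](\zeta)}=O(e^{-cN})$.

Since $e^{-Tz/2}Y=e^{S+V-\delta z/2}$, the terms of $\Xi/2$ of degree at most $j+1$ are
$$
Q\cosh S+\Big((V(z)-\delta z/2)Q+\sum_r\frac{Q_r}{2N^2(\zeta_r-z)^2}\Big)\sinh S .
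$$
The first is holomorphic inside $\gamma$, so it contributes nothing. The others give \eqref{NEK}.

For \eqref{TRA}, note that $\tau\mapsto e^{2\pi ik\tau}\sE^\tau(Q;\Omega)$ has period $1$. It is smooth apart from at most four jumps per period, each of size $O(e^{-cN})$. Between the jumps, differentiation in $\tau$ translates all particles at speed $1/N$. This multiplies the weight by $-TNv_1$ and changes $V$ at rate $-(G'+V')/N$. Now integrate the derivative over a period.
\end{proof}

\subsection{The critical window}
Let $w_N$ be the maximum over time of the distance between the highest and lowest of $N$ non-intersecting standard Brownian bridges of duration $1$. Put $\mathcal F_N(T)=\PP(w_N<2\pi\sqrt{N/T})$. Baik \& Liu \cite[Proposition 1.1 and Theorem 1.1]{BL} show that
\begin{equation}\label{BL1}
\mathcal F_N(T)=C_NT^{N^2/2}\int_0^1\sum_{\La=(\la+\varrho+\tau)/N}\Delta(\La)^2e^{-NT|\La|^2/2}\,d\tau
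\end{equation}
with $C_N$ independent of $T$, and that $2^{2/3}N^{1/6}(w_N-2\sqrt N)$ converges in law to the GUE Tracy--Widom distribution function $\mathcal F$. As $\mathcal F$ is continuous, we have, locally uniformly in $s$,
\begin{equation}\label{BL2}
f_N(s):=\mathcal F_N\big(\pi^2(1-(2N)^{-2/3}s)\big)\to\mathcal F(s)>0 .
\end{equation}

We draw two consequences at $T=\pi^2$. First, under the probability measure proportional to $\int_0^1\sE^\tau d\tau$, the variable $|\La|^2-N/T$ has Laplace transform
$$
e^{-Nt/T}\Big(1-\frac{2t}{NT}\Big)^{-N^2/2}\frac{\mathcal F_N(T-2t/N)}{\mathcal F_N(T)}\to e^{t^2/T^2}.
$$
Since $v_2=m_2+1/(12N^2)-1/T_0$, it follows that
\begin{equation}\label{V2}
\av{(Nv_2)^r}_0\text{ converges to the $r$th moment of the Gaussian law }\mathcal N(0,2/T^2).
\end{equation}
Second, the bridges are the eigenvalues of a Hermitian Brownian bridge, of which $w_N$ is a convex function. By the Pr\'ekopa--Leindler inequality, $\log\PP(w_N<x)$ is concave in $x$. Concave functions which converge pointwise have bounded derivatives at interior points, so
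\begin{equation}\label{DER}
\mathcal F_N'(\pi^2)/\mathcal F_N(\pi^2)=O(N^{2/3}).
\end{equation}

Our expansions will use the scales
$$
e_\nu=N^{-\nu_1}\delta^{\nu_2}y_{\nu_3},\qquad y_r=N^{-2r}\mathcal F_N^{(r)}(T)/\mathcal F_N(T),\qquad\nu\in\Z_+^3 .
$$
If $T_0\ne\pi^2$, only indices $\nu=(\nu_1,0,0)$ are allowed. Put $|\nu|=\nu_1+\nu_2+\nu_3$. We say that a quantity \emph{has an expansion} if there are coefficients $A_\nu$, independent of $N$ and $\delta$, such that for every $J$ it equals $\sum_{|\nu|<J}A_\nu e_\nu+O(\epsilon^J)$.

\subsection{Moments of the Stieltjes transform}
\begin{prop}\label{MOM}
Let $k$ be admissible. The following hold locally uniformly off $I$.
\begin{enumerate}
\item[\rm(a)] $\|V(z)\|_p=O(\epsilon)$ for all $p<\infty$. If $T_0\ne\pi^2$, then $\bar V(z)=O(N^{-2})$.
\item[\rm(b)] For $\delta=0$, the moments $\av{\prod_rNV(\zeta_r)}_k$ converge to those given by Wick's formula with mean $2\pi ik/(T\mathsf s(\zeta))$ and covariance $B$.
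\item[\rm(c)] $e_\nu=O(\epsilon^{|\nu|})$, and each $\av{\prod_rV(\zeta_r)}_k$ has an expansion with holomorphic coefficients.
\end{enumerate}
\end{prop}
\begin{proof}
(a) By Lemma \ref{CONC}, it suffices to bound $\bar V$ for $\delta=0$. By symmetry $\bar v_1=0$. If $T_0=\pi^2$, then $\bar v_2=O(1/N)$, since both $Nv_2$ and $N(v_2-\bar v_2)$ have bounded second moment under $\av\cdot_0$. Apply \eqref{NEK} with $\tau=0$ and $j=0$. By Lemma \ref{CONC}(b), the mean of $\mathcal R$ is $O(|\bar V|^2+N^{-2})$. The Cauchy projection is bounded on $L^2(\gamma)$, so
$$
\|\bar V\|_{L^2(\gamma)}\le C\Big(\sup_\gamma|\bar V|\cdot\|\bar V\|_{L^2(\gamma)}+N^{-2}+N^{-1}1_{\{T_0=\pi^2\}}\Big).
$$
By the large deviation principle, $\sup_\gamma|\bar V|\to0$, so the first term can be absorbed. The resulting bound extends outside $\gamma$ by Cauchy's formula, and $\gamma$ may be taken arbitrarily close to $I$.

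(b) Multiply \eqref{NEK} and \eqref{TRA} by $N^{j+1}$. By (a), the terms containing $\mathcal R$ or $V'$ are $O(1/N)$. For $T\ne\pi^2$, what remains is Wick's recursion, with the stated mean and with covariance
$$
-\frac1{\sigma(\zeta)}\Big(\frac12\sC\Big[\frac\sigma{(\omega-z)^2}\Big](\zeta)+1_{\{T>\pi^2\}}\frac{G'(\omega)}T\Big).
$$
By partial fractions,
$$
\sC\Big[\frac\sigma{(\omega-z)^2}\Big](\zeta)=\pd_\omega\frac{\sC[\sigma](\omega)-\sC[\sigma](\zeta)}{\omega-\zeta}.
$$
Using the formula for $S'$ in Lemma \ref{EQ}, the covariance reduces to \eqref{BDEF}.

For $T=\pi^2$, pass to a subsequence along which all moments converge. In the limit, the two equations give Wick's recursion for any product containing a factor $NV(\zeta)-Nv_2/\sigma(\zeta)$. As $v_2$ is a contour integral of $V$, these relations and \eqref{V2} determine all the limiting moments. The centred Wick moments with covariance $B$ satisfy the same relations. Indeed, \eqref{NEK} holds for them because $\sigma(z)\{B(z,\omega)+\frac12(\omega-z)^{-2}\}$ is holomorphic in $z$ inside $\gamma$. Equation \eqref{TRA} holds because $\zeta^2B(\zeta,\omega)\to-G'(\omega)/T$ as $\zeta\to\infty$. Finally \eqref{V2} holds because $B_{22}=2/T^2$.

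(c) Suppose first that $T_0=\pi^2$. Differentiating \eqref{BL1} gives, up to $O(e^{-cN})$,
$$
\av{v_2^r}_0=\frac1{\mathcal F_N}\Big(\frac1T-\frac1{T_0}+\frac1{12N^2}-\frac2{N^2}\pd_T\Big)^r\mathcal F_N=(-2)^ry_r+\sum_{r'<r}u_{rr'}(\delta,1/N)\,y_{r'},
$$
where $u_{rr'}$ is analytic and vanishes to order at least $r-r'$ at the origin. By (a) and induction, $y_r=O(\epsilon^r)$, and $\av{v_2^r}_0$ has an expansion.

Now consider, for any $T_0$, monomials in $1/N$, $\delta$, $v_2$ and $j$ values of $V$. Here $v_2$ has degree one, and $\delta,v_2$ occur only if $T_0=\pi^2$. By contour integration, Lemma \ref{LOOP} applies also when $Q$ contains powers of $v_2$. If $j=0$, the mean of the monomial has an expansion, as just shown. If $j\ge1$, apply \eqref{NEK}, then \eqref{TRA} to any term containing $v_1$, and Taylor expand $\mathcal R$. This expresses the mean through means of monomials which have either higher degree, or the same degree and fewer values of $V$. The operations used are contour integration, differentiation and multiplication by fixed holomorphic functions, all of which preserve locally uniform estimates. By (a), monomials and Taylor remainders of degree $J$ contribute $O(\epsilon^J)$. So the recursion reaches any given precision in finitely many steps, and the coefficient it assigns to each $e_\nu$ does not depend on that precision.
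\end{proof}

\section{Rate of convergence and fluctuations}\label{FL}
\subsection{From the ensemble to Wilson loops}
We keep the conventions of Section \ref{ENS} and put $R_1=2R+2$. By the Euler--Maclaurin formula, there are constants $b_r$ such that, on $\Omega$, for all $j$ and $J$,
\begin{equation}\label{EM}
m_j-\mu_j=v_j+\sum_{2\le r<J}\frac{b_rN^{-r}}{2\pi i}\oint_{|z|=R+1}(z^j)^{(r)}(G+V)(z)\,dz+O_J(R_1^jN^{-J}).
\end{equation}
Here $v_j$ is the integral of $z^jV(z)/2\pi i$ over the same circle, on which $|(z^j)^{(r)}|\le C_rR_1^j$. In particular $\|m_j-\mu_j\|_p\le C_pR_1^j\epsilon$.

For a diagram with $d$ legs, the product $\prod_fm_{d(f)}$ has at most $d$ non-trivial factors. Expand it in the differences $m_j-\mu_j$, keeping the terms with fewer than $J$ of them. There are at most $2^d$ such terms. The remainder is a sum of at most $2^d$ products, each with $J$ differences and with its other factors bounded by $R^{d(f)}$. Hence
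\begin{equation}\label{TAY}
\|\text{remainder}\|_p\le C_{J,p}(2R_1)^d\epsilon^J .
\end{equation}
By \eqref{ABS}, such bounds can be summed over all diagrams.

Splitting diagrams into connected components gives
\begin{equation}\label{CUM}
\cW_\La(\bl)=\sum_\pi\prod_{A\in\pi}\mathcal K(\bl_A),\qquad \mathcal K(\bl_A)=\sum_{g\ge0}N^{2-2g-|A|}F_g(\bl_A;m),
\end{equation}
where $\pi$ runs over partitions of $\{1,\dots,n\}$. For loops of total length $L$ in the chart, \eqref{ABS} and Lemma \ref{CONC}(a) give
\begin{equation}\label{OFF}
\sE^\tau(|\cW_\La(\bl)|;\Omega^c)\le CN^ne^{C(L+L^2)-cN}.
\end{equation}

\subsection{Proof of Theorems \ref{RATE} and \ref{CLT}}
Take $\delta=0$. At a point $x$, the Lambert projection from $o$ expands lengths by at most $C/\operatorname{dist}(x,o)$, which is integrable in $o$. Averaging over $o$, we see that any loop of length at most $L$ on $\Sbb_T$ has length at most $CL$ in some chart. So we may work with lengths in the chart.

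By \eqref{TAY} and \eqref{CUM}, in every norm $\|\cdot\|_p$ and uniformly for loops of bounded length,
\begin{align}
\mathcal K(l)-NF_0(l;\mu)&=\sum_j\pd_jF(l)\,N(m_j-\mu_j)+O(1/N),\label{K1}\\
\mathcal K(l,l')&=F_0(l,l';\mu)+O(1/N),\qquad \mathcal K(\bl_A)=O(1/N)\quad(|A|\ge3).\label{K2}
\end{align}
The sum in \eqref{K1} is bounded in every $\|\cdot\|_p$, and its tails are small uniformly in $N$. By Theorem \ref{GF} and \eqref{OFF}, it follows that $\E(\tr H_l)\to F_0(l;\mu)$, which identifies $\Phi_T(l)$. If $T\ne\pi^2$, then Proposition \ref{MOM}(a) and \eqref{EM} show that the sum in \eqref{K1} has mean $O(1/N)$ under $\sE^0(\,\cdot\,;\Omega)$. This gives the bound on the bias.

By Theorem \ref{GF}, the moment $\E\prod_j(\Tr H_{l_j}-N\Phi_T(l_j))$ is the $\sE^0$-mean of the sum over partitions in \eqref{CUM}, with each singleton factor $\mathcal K(l_j)$ replaced by $\mathcal K(l_j)-N\Phi_T(l_j)$. By \eqref{OFF}, \eqref{K1} and \eqref{K2}, it is bounded. Since $\overline{\Tr H_l}=\Tr H_{l^{-1}}$, taking equally many copies of $l$ and $l^{-1}$ completes the proof of Theorem \ref{RATE}.

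For admissible $k$, Fourier inversion in $\tau$ shows that the same moment, conditioned on $\kappa_N=k$, is the $\av\cdot_k$-mean of the same sum, up to $o(1)$. Only singletons and pairs survive in the limit. By \eqref{K1}, \eqref{EM} and Proposition \ref{MOM}(b), the singletons obey Wick's formula in the limit, with mean $ik\Psi(l)$ and covariance $\sum_{j,j'}B_{jj'}\pd_jF(l)\pd_{j'}F(l')$. The pairs add $F_0(l,l';\mu)$ to the covariance.

Thus all conditional moments of the real and imaginary parts converge to Gaussian moments, with a covariance which does not depend on $k$. This gives conditional convergence in law to $\xi+ik\Psi$. As $\kappa_N\to\kappa$ in law, the joint convergence in Theorem \ref{CLT} follows. The unconditional moments converge by Theorem \ref{RATE}. \qed

\section{Strong convergence}\label{SC}
\subsection{An expansion for long loops}
Fix $k\ge0$ admissible, and write $\E_k$ for expectation conditioned on $|\kappa_N|=k$. Fix a compact set in the chart of $\Sbb_{T_0}$. For large $N$ it lies also in the chart of $\Sbb_T$, for all $T$ in the window.

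\begin{prop}\label{LONG}
There are coefficients $a_\nu(l)$ and a constant $C_0$, independent of $J$ and $\nu$, with the following property. For all $J$, and all loops $l$ in the compact set of length at most $L$, where $1\le L\le N^{1/4}$,
$$
\Big|\E_k(\tr H_l)-\sum_{|\nu|<J}a_\nu(l)e_\nu\Big|\le C_Je^{C_0L}\epsilon^J,\qquad |a_\nu(l)|\le C_\nu e^{C_0L}.
$$
Moreover $a_0(l)=\Phi_{T_0}(l)$ and $a_{(1,0,0)}(l)=0$.
\end{prop}
\begin{proof}
By Theorem \ref{GF} and \eqref{OFF}, up to $O(e^{-cN})$, $\E_k(\tr H_l)$ is the average of the means of $\sum_gN^{-2g}F_g(l;m)$ under $\av\cdot_k$ and $\av\cdot_{-k}$. By \eqref{EM}, \eqref{TAY} and Proposition \ref{MOM}(c), the mean of $\prod_fm_{d(f)}$ has an expansion, whose coefficients are $O_\nu((2R_1)^{d(D)})$ and whose remainders are $O_J((2R_1)^{d(D)}\epsilon^J)$.

To sum over diagrams, let $X$ be an $M\times M$ GUE matrix with $\E\tr X^2=1$. Then $\E\tr X^{2e}$ is the sum of $M^{-2g}$ over the pairings of $2e$ points on a circle, $g$ being the genus. Also, by \cite{HT}, for $t\ge0$,
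$$
\E\tr e^{tX}=e^{t^2/2M}\sum_{r=0}^{M-1}\frac{(M-1)\cdots(M-r)}{M^r}\frac{t^{2r}}{r!(r+1)!}\le e^{2t+t^2/2M}.
$$
Legs do not affect the genus. So, with $M=\lceil L\rceil$,
$$
\sum_DM^{-2g(D)}|I_D(l)|(2R_1)^{d(D)}\le e^{CL}\,\E\tr e^{LX/\sqrt{4\pi}}\le e^{C'L}.
$$
Diagrams of genus at least $J$ therefore contribute $O((M/N)^{2J}e^{C'L})$, and those of genus $g<J$ have total weight at most $M^{2g}e^{C'L}$. This proves the estimates with $C_0=C'+1$.

When $\delta=0$, \eqref{DER} and Proposition \ref{MOM}(c) give
\begin{equation}\label{SMALL}
e_\nu=O(N^{-4/3})\qquad\text{for }\nu\ne0,\ \nu\ne(1,0,0).
\end{equation}
In the proof of Theorem \ref{CLT}, the conditional means $\pm ik\Psi(l)$ cancel on averaging, so $N(\E_k(\tr H_l)-\Phi_{T_0}(l))\to0$. This identifies $a_0$ and $a_{(1,0,0)}$.
\end{proof}

\subsection{A property of the Tracy--Widom distribution}
\begin{lem}\label{TRANS}
The function $\mathcal F$ is annihilated by no non-zero linear differential operator with polynomial coefficients.
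\end{lem}
\begin{proof}
We have $\mathcal F=\sum_{n\ge0}(-1)^nE_n$, where $E_0=1$ and
$$
E_n(s)=\frac1{n!}\int_{(0,\infty)^n}\det\Big(\int_0^\infty\Ai(s+x_j+u)\Ai(s+x_k+u)\,du\Big)_{j,k}dx .
$$
Each $E_n$ is entire. It is positive on $\R$, since the Airy kernel is positive of infinite rank. For $\re s\ge0$ and $x\ge0$ we have $\re(s+x)^{3/2}\ge\re s^{3/2}+x^{3/2}$. The bound $|\Ai(z)|\le C|e^{-2z^{3/2}/3}|$ for $\re z\ge0$ and Hadamard's inequality then give
$$
|E_n(s)|\le\frac{C^nn^{n/2}}{n!}\,|e^{-4ns^{3/2}/3}|,\qquad\re s\ge0 .
$$
By Cauchy's estimate on discs of radius $|s|^{-1/2}$, the derivatives of $E_n$ obey the same bound on $\{\re s\ge1\}$, up to polynomial factors.

Let $\mathcal D$ be an operator with polynomial coefficients, and suppose that $\mathcal D(\sum_{r\ge n}t_rE_r)=0$ with $(t_r)$ bounded and $t_n\ne0$. Then $e^{4ns^{3/2}/3}\mathcal DE_n(s)$ has polynomial growth on $\{\re s\ge1\}$ and decays faster than any exponential along the real axis. By the Phragm\'en--Lindel\"of theorem it vanishes, so $\mathcal DE_n=0$.

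Taking $\mathcal D=1$ shows that the $E_n$ are linearly independent. If $\mathcal D\mathcal F=0$, then induction shows that $\mathcal DE_n=0$ for all $n$. Thus $\mathcal D$ has an infinite-dimensional kernel, and so $\mathcal D=0$.
\end{proof}

\subsection{Proof of Theorem \ref{STRONG}}
Write $T_0$ for the given area. The empirical spectral measure of a self-adjoint $H_P$ converges weakly in probability to $\nu_P$, by Theorem \ref{RATE}. So it suffices to exclude eigenvalues away from the support of $\nu_P$; the statement on norms then follows by considering $P^*P$. Since $(\kappa_N)$ is tight, we may work under $\E_k$ for a fixed admissible $k$.

Let $P=P^*$, and scale $P$ so that the moduli of its coefficients sum to at most $1$. Let $\mathsf T_q$ be the Chebyshev polynomial of degree $q$. Then $\mathsf T_q(P)$ is a combination of loops of length $O(q)$, with coefficients whose moduli sum to at most $3^q$. Put $b_\nu(q)=a_\nu(\mathsf T_q(P))$. By Proposition \ref{LONG}, there is a constant $C_1$ such that, for $q\le cN^{1/4}$ and all $J$,
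\begin{equation}\label{CHEB}
\Big|\E_k(\tr\mathsf T_q(H_P))-\sum_{|\nu|<J}b_\nu(q)e_\nu\Big|\le C_Je^{C_1q}\epsilon^J,\qquad |b_\nu(q)|\le C_\nu e^{C_1q}.
\end{equation}
By unitarity, $|\tr\mathsf T_q(H_P)|\le1$ for every $N$ and every $T$ in the window.

\medskip
\emph{Step 1: $b_\nu(q)=O(e^{\ve q})$ for all $\nu$ and all $\ve>0$.}
Suppose not. Pass to a subsequence of $q$ along which all the limits $r_\nu=\lim q^{-1}\log|b_\nu(q)|\in[-\infty,C_1]$ exist, and at least one is positive. Put
$$
w(\nu)=\nu_1+\tfrac23\nu_2+\tfrac43\nu_3 .
$$
For small $x>0$, the maximum of $r_\nu-xw(\nu)$ is positive and is attained on a finite set $A$. By avoiding countably many values of $x$, we can ensure that $w$ is constant on $A$. Take $N=\lceil e^{xq}\rceil$. Choose $J$ so that $2Jx/3>C_1$ and $|\nu|<J$ on $A$. Since $\epsilon=O(N^{-2/3})$, \eqref{CHEB} gives, for large $q$,
\begin{equation}\label{BDD}
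\Big|\sum_{|\nu|<J}b_\nu(q)e_\nu\Big|\le2 .
\end{equation}
Let $M_q=\max_{|\nu|<J}|b_\nu(q)|N^{-w(\nu)}$, which tends to infinity. Along a further subsequence, $b_\nu(q)N^{-w(\nu)}/M_q\to\beta_\nu$, where the $\beta_\nu$ vanish off $A$ and are not all zero.

If $T_0\ne\pi^2$, then $e_\nu=N^{-w(\nu)}$ and $A$ is a single index. Dividing \eqref{BDD} by $M_q$ gives a contradiction.

If $T_0=\pi^2$, take $T=\pi^2(1-(2N)^{-2/3}s)$ with $0<s<1$. In the notation of \eqref{BL2},
$$
e_\nu=C'_\nu N^{-w(\nu)}s^{\nu_2}f_N^{(\nu_3)}(s)/f_N(s)
$$
with constants $C'_\nu\ne0$. Multiply \eqref{BDD} by $f_N(s)/M_q$. Since $f_N\to\mathcal F$ boundedly, we may pass to the limit in the sense of distributions, to get
$$
\sum_{\nu\in A}C'_\nu\beta_\nu s^{\nu_2}\mathcal F^{(\nu_3)}(s)=0
$$
on $(0,1)$, and hence everywhere by analyticity. As $w$ is constant on $A$, the pairs $(\nu_2,\nu_3)$ are distinct, so the operator is non-zero. This contradicts Lemma \ref{TRANS}.

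\medskip
\emph{Step 2: there are no outliers.}
Take $T=T_0$. By Step 1, \eqref{CHEB}, \eqref{SMALL} and the last statement of Proposition \ref{LONG}, for all $\ve>0$, all $J$ and $q\le cN^{1/4}$,
\begin{equation}\label{FIN}
\Big|\E_k(\tr\mathsf T_q(H_P))-\int\mathsf T_q\,d\nu_P\Big|\le C_{\ve,J}\big(e^{\ve q}N^{-4/3}+e^{C_1q}N^{-J}\big).
\end{equation}
Let $x_0\in[-1,1]$ lie outside the support of $\nu_P$, and set
$$
h(x)=\big(1-(x-x_0)^2/4\big)^n,\qquad n=\lceil\theta\log N\rceil .
$$
Choose $\theta$ so large that $h\le N^{-2}$ on the support. On $[-1,1]$ we have $0\le h\le1$, so the Chebyshev coefficients of $h$ are at most $2$ in modulus. Apply \eqref{FIN} for $q\le2n$, with $2\ve\theta<1/20$ and $J>2C_1\theta+2$. This gives
$$
\E_k(\Tr h(H_P))=O(N^{-1/4}).
$$
On a neighbourhood of $x_0$ which does not depend on $N$, we have $h\ge N^{-1/8}$ for large $N$. So the conditional probability that $H_P$ has an eigenvalue there is $O(N^{-1/8})$. Finitely many such neighbourhoods cover the points of $[-1,1]$ lying at distance at least any given positive number from the support. This completes the proof. \qed

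\end{document}
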